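# Dressing flows and the cubic Schrödinger equation below white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** White noise on the circle is critical for the cubic nonlinear Schrödinger equation, in both the usual and the probabilistic scaling. We show that the Wick ordered defocusing equation can nevertheless be solved for all time from Gaussian data that are rougher than white noise by up to $1/12$ of a derivative. The solutions are limits of $L^2$ solutions, and they form a flow which leaves the law of the data quasi-invariant. The proof lets the commuting flows of the equation act by dressing on the factors of the monodromy matrix.

## 1. Introduction

The study of dispersive equations with random data began with Bourgain's work on the Schrödinger equation on $\mathbb T=\mathbb R/\mathbb Z$ [B2]. The basic example is the Wick ordered defocusing cubic equation
$$i\partial_tu=-\partial_x^2u+2\Big(|u|^2-2\int_{\mathbb T}|u|^2\Big)u, \tag{1.1}$$
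which has a continuous global flow $S_t$ on $L^2(\mathbb T)$ [B1]. The standard family of random data is
$$\xi=\sum_{n\in\mathbb Z}\langle n\rangle^{\alpha}g_ne^{2\pi inx},\qquad \langle n\rangle=(1+|n|^2)^{1/2}, \tag{1.2}$$
where the $g_n$ are independent standard complex Gaussians. Almost surely, $\xi\in H^s$ exactly when $s<-\frac12-\alpha$.

The range $\alpha<0$ is covered by the theory in Fourier–Lebesgue spaces [GH], [OW]; see also [CO]. The case $\alpha=0$ is white noise. Oh, Quastel and Valkó showed that white noise is a weak limit of invariant measures [OQV], and Oh, Tzvetkov and Wang solved the analogous problem for fourth order dispersion [OTW]. For (1.1) itself, a strong solution with white noise data has been obtained in the recent preprint [WN].

The exponent $s=-\frac12$ is critical for the scaling symmetry, and also for the probabilistic scaling of Deng, Nahmod and Yue [DNY1], [DNY2]. The latter is the proposed threshold for almost sure well-posedness (see [OT] for a discussion of probabilistic ill-posedness). For $\alpha>0$, the resonant part $\langle n\rangle^{3\alpha}|g_n|^2g_n$ of the nonlinearity is rougher than the data by a power of $n$. The question is whether (1.1) can be solved at all in this supercritical range. We know of no earlier result there.

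We answer this question affirmatively. Our main result, Theorem 4.4, is that for $0<\alpha\le\frac1{12}$ the solutions issuing from the regularization (4.1) of $\xi$ converge in probability, uniformly on bounded time intervals. No renormalization beyond (1.1) is needed. The limit is a flow, and its law at each time is equivalent to the law of $\xi$. Thus probabilistic scaling is not the threshold for this equation.

One step of the proof has a parallel in Li's paper on CMV matrices [Li], which builds on [STS]. There the Lax equation of the Ablowitz–Ladik hierarchy is lifted from a CMV matrix to its factors, each of which moves in a dressing orbit. We apply a similar lift to the monodromy matrix of the Dirac operator. Its factors are transfer matrices, and these remain continuous when the potential becomes (1.2). The lifted flows of finitely many actions therefore survive the limit. We then show that all the remaining angles can be rotated arbitrarily with almost no effect on the factors or on the Gaussian measure.

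Several ideas are borrowed. Solving rough problems by extending the frequencies goes back to Kappeler and Topalov [KT]; see also [KM]. Combining commuting flows with invariant measures is the method of [KMV], and Gibbs measures were studied in action-angle variables in [MV]. The conserved quantity in (3.4) is of the type introduced in [KVZ], and we use it as a modified energy in the manner of [Tz].

## 2. Transfer matrices and dressing flows

Let $q\in L^2(\mathbb T)$ and $z=\lambda+iy$, and put
$$A=izJ+Q,\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad Q=\begin{pmatrix}0&q\\ \bar q&0\end{pmatrix}.$$
Let $T(x',x;z)$ be the transfer matrix of $\psi'=A\psi$ from $x$ to $x'$. The monodromy matrix is $M_x=T(x+1,x)$, and $\Delta=\frac12\operatorname{tr}M_x$. We call $F_q(x)=T(x,0;0)$, $0\le x\le1$, the *frame* of $q$.

We recall some Floquet theory (see [GK]). For $y>0$, the matrix $M_x$ has eigenvectors $(1,s_+)^t$ and $(s_-,1)^t$, with $|s_\pm|<1$ and eigenvalues $e^{ik}$ and $e^{-ik}$. Here $ik$ is the increment over one period of $\log\psi_1$, where $\psi$ is the solution along the first eigenvector. Thus $k=z-i\int qs_+$, $\cos k=\Delta$ and $\operatorname{Im}k\ge y$.

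The function $k$ is continuous up to $\mathbb R$. There $\operatorname{Re}k$ is nondecreasing, and $v=\operatorname{Im}k$ vanishes exactly on the set $E=\{|\Delta|\le1\}$ of bands. The $n$-th gap is the interval $\mathcal G_n\subset\mathbb R$ on which $\operatorname{Re}k=\pi n$. It may be a point. By reflection, $k$ extends to the complement of the nondegenerate gaps, and so does
$$G(x,z)=\frac{M_x-\Delta}{i\sin k}=\frac1{1-s_+s_-}\begin{pmatrix}1+s_+s_-&-2s_-\\2s_+&-1-s_+s_-\end{pmatrix}. \tag{2.1}$$
The last expression is for $y>0$, and $\|G(x,\bar z)\|=\|G(x,z)\|$. We have
$$G^2=I,\qquad \partial_xG=[A,G],\qquad \delta k=-\frac i2\int_0^1\operatorname{tr}(G\,\delta A)\,dx. \tag{2.2}$$

The actions are $I_n=\frac2\pi\int_{\mathcal G_n}v$, and $X_n=-i\,\partial I_n/\partial\bar q$ are their Hamiltonian vector fields. We shall use the following consequences of the Birkhoff coordinates of Grébert and Kappeler [GK].

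- The $I_n$ are real analytic on $L^2$. Their flows $R^n_\tau$ commute and are $2\pi$-periodic.
- They combine into a jointly continuous action $R_\vartheta=\prod_nR^n_{\vartheta_n}$ on $L^2$ of the compact group $(\mathbb R/2\pi\mathbb Z)^{\mathbb Z}$.
- This action preserves $k$, the mass $\mathfrak m=\int|q|^2$ and, on $H^1$, the energy $\mathcal H=\int|q'|^2+|q|^4$.
- Potentials with finitely many nondegenerate gaps are smooth, and are dense in $L^2$.

Fix $a\in(0,\frac13)$. For $L\ge1$, let
$$\mathcal S_L=\{q\in L^2:\ |k(z)-z|\le L\langle z\rangle^a\ \text{ for all } y\ge0\}.$$
This set is invariant under $R_\vartheta$. Since $|k-z|\le\|q\|_{L^1}$, every $q$ belongs to some $\mathcal S_L$. In this section constants may depend on $L$.

Let $\Gamma_n$ be the positively oriented rectangle whose vertical sides cross $\mathbb R$ where $k=\pi(n\pm\frac12)$, and whose horizontal sides lie on $y=\pm\langle n\rangle^a$. For $q\in\mathcal S_L$ we have $|z-\pi n|\le C\langle n\rangle^a$ on $\Gamma_n$.

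**Proposition 2.1.** *(a) We have*
$$X_n(x)=\frac1{2\pi i}\oint_{\Gamma_n}G_{12}(x,z)\,dz. \tag{2.3}$$
*The map $X_n:L^2\to H^1$ and its derivative are bounded on bounded sets.*

*(b) If $0\notin\Gamma_n$, put $V_n(x)=-\frac1{4\pi}\oint_{\Gamma_n}G(x,z)\frac{dz}z$. Along the flow $R^n_\tau$, the factors $T=T(x',x;0)$ of the monodromy matrix obey the dressing equation*
$$\partial_\tau T=V_n(x')\,T-T\,V_n(x). \tag{2.4}$$

*(c) For $y>0$ we have $\|G(\cdot,z)\|_{L^1}\le C\operatorname{Im}k/y$. For $q\in\mathcal S_L$,*
$$\oint_{\Gamma_n}\|G(\cdot,z)\|_{L^1}\,|dz|\le C\langle n\rangle^a. \tag{2.5}$$

*Proof.* (a) The jump of $k$ across a gap is $2iv$, so $I_n=\frac i\pi\oint_{\Gamma_n}k\,dz$. Now (2.3) follows from (2.2).

We have $|\sin k|\ge\sinh|y|$, and $\Delta=0$ where $\Gamma_n$ meets $\mathbb R$. Hence $|\sin k|$ is bounded below on $\Gamma_n$ in terms of a bound for $\Delta$ near $\Gamma_n$. The bounds on $X_n$ then follow from the first formula in (2.1).

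(b) By (2.2), $\partial_xV_n-[Q,V_n]=\frac1{4\pi i}\oint[J,G]\,dz$. The right side is off-diagonal with entries $X_n$ and $\overline{X_n}$, so it equals $\partial_\tau Q$. This zero curvature relation is equivalent to (2.4).

(c) Every solution satisfies $\partial_x(|\psi_1|^2-|\psi_2|^2)=-2y|\psi|^2$. Applied to the two Floquet solutions, this gives
$$\int_0^1\frac{1+|s_\pm|^2}{1-|s_\pm|^2}\,dx=\frac{\operatorname{Im}k}y.$$
The first assertion follows, and it takes care of the horizontal sides of $\Gamma_n$.

Next, $JG=(I-S)(I+S)^{-1}$, where $S$ is off-diagonal with entries $s_-,s_+$. So $JG$ has positive real part, and its Herglotz representation gives $y\|\partial_yG\|\le2\operatorname{Re}G_{11}$. By (2.2), $\int\operatorname{Re}G_{11}\,dx=\partial_y\operatorname{Im}k$. With $Y=\langle n\rangle^a$, we obtain on a vertical side
$$\int_0^Y\|G(\cdot,\lambda+iy)\|_{L^1}dy\le Y\|G(\cdot,\lambda+iY)\|_{L^1}+2\operatorname{Im}k(\lambda+iY)\le CY.\qquad\square$$

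In $\mathcal S_L$ the bands may be exponentially short. The next result shows that this does not affect the frequencies of (1.1).

**Proposition 2.2.** *There are functions $\omega_n$ on $L^2$, depending only on $k$, with the following properties.*

*(a) $S_tq=R_{t\omega(q)}q$.*

*(b) $|\omega_n|\le C\langle n\rangle^2$ on $\mathcal S_L$.*

*(c) If $q_j,q_j'\in\mathcal S_L$ and $k_j-k_j'\to0$ locally uniformly in $y>0$, then $\omega_n(q_j)-\omega_n(q_j')\to0$.*

*Proof.* In Steps 1–3 the potentials are finite-gap and lie in $\mathcal S_L$.

*Step 1: definition of the frequencies.* The matrix $G$ is holomorphic at infinity, with value $J$. From (2.2),
$$G_{12}=-\frac{iq}z-\frac{q'}{2z^2}+\frac{|q|^2q-q''/2}{2iz^3}+\cdots,\qquad k=z-\frac{\mathfrak m}{2z}+\cdots.$$
Let $\Omega$ be the Abelian integral of the second kind with vanishing periods around the gaps and with $f:=\Omega-2k^2=O(1/z)$. It is holomorphic off the gaps and real on $E$. Its real part is constant on each $\mathcal G_n$, and we call this constant $\omega_n/2$.

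Across a gap, $G$ and $\operatorname{Im}\Omega$ change sign. Contracting a large circle onto the gaps therefore gives
$$-i(-q''+2|q|^2q-4\mathfrak mq)=\frac1{2\pi i}\oint2\Omega\,G_{12}\,dz=\sum_n\omega_nX_n.$$
This proves (a) for finite-gap potentials.

*Step 2: a priori bounds.* Extend $\operatorname{Im}k$, $\operatorname{Im}\Omega$ and $w=\operatorname{Im}f$ evenly from the upper half-plane. The first two are harmonic off $E$ and vanish on $E$. For a large number $R$, let $\Sigma=\sup_{\lambda\in\mathbb R}|w(\lambda)|/(R+|\lambda|)^{2a}$, which is finite. By the Poisson formula, $|w(z)|\le C_0\Sigma(R+|z|)^{2a}$. In this step $C_0$ denotes constants depending only on $a$.

Fix $\lambda_0\in\mathbb R$ and put $\ell=(R+|\lambda_0|)^a$ and $r=C_1L\ell$, where $C_1\ge1$. We take $R$ so large that $r\le R+|\lambda_0|$. On the box $|\lambda-\lambda_0|\le r$, $|y|\le r/2$, the function
$$h=\operatorname{Im}\Omega-4\lambda_0\operatorname{Im}k=w+4(\operatorname{Re}k-\lambda_0)\operatorname{Im}k$$
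is bounded by $B=C_0(\Sigma\ell^2+r^2)$. The function
$$\frac{8B}{3r}\operatorname{Im}k+\frac{4B}{3r^2}\big((\lambda-\lambda_0)^2-y^2\big)$$
is harmonic off $E$, nonnegative on $E$, and at least $B$ on the boundary of the box. By the maximum principle,
$$|h(\lambda_0+iy)|\le\frac{3B}r\operatorname{Im}k(\lambda_0+iy),\qquad |y|\le r/2. \tag{2.6}$$

At $y=0$ this gives $|w(\lambda_0)|\le(C_0\Sigma/C_1+C_0C_1L^2)\ell^2$. Choose $C_1$ with $C_0/C_1\le\frac12$. Then $\Sigma\le C$. Returning to (2.6), we obtain
$$|w(z)|\le C\langle z\rangle^{2a},\qquad |\operatorname{Im}\Omega|\le C\langle z\rangle\operatorname{Im}k\ \ (|y|\le\tfrac12),\qquad |\Omega'|\le C\langle\lambda\rangle k'\ \text{ on the bands}. \tag{2.7}$$

To control the real part of $f$, consider $(k-z)f'$. It is real on the bands and decays at infinity. On $\mathcal G_n$ we have $(\operatorname{Re}f)'=2(v^2)'$, so its imaginary part there is
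$$\big((\pi n-\lambda)w\big)'+w+\tfrac43(v^3)'.$$
Cauchy's formula and an integration by parts give
$$f(z)=(k(z)-z)f'(z)-\frac1\pi\int_{\mathbb R}\frac{(\operatorname{Re}k-t)w+\frac43v^3}{(t-z)^2}\,dt. \tag{2.8}$$
Also $f'(z)=\frac1\pi\int w(t)(t-z)^{-2}dt$. Since $3a<1$, we conclude that
$$|f(z)|\le C\langle z\rangle^{3a}/y. \tag{2.9}$$

*Step 3: convergence.* Suppose $k_j\to k$ locally uniformly in $y>0$. Then $\Delta_j\to\Delta=\cos k$ locally uniformly in $\mathbb C$. By (2.9), the $\Omega_j$ form a normal family in $y>0$.

Let $\Omega$ and $\tilde\Omega$ be two limit points. The even extension of $\operatorname{Im}(\Omega-\tilde\Omega)$ is harmonic off the limiting set $E$, and by (2.7) it tends to zero at $E$. Its modulus is thus subharmonic in $\mathbb C$. This modulus is $O(\langle z\rangle^{2a})$, and by (2.9) it tends to zero along the imaginary axis. The Phragmén–Lindelöf theorem in the left and right half-planes shows that it is bounded, hence zero. By (2.9) again, $\Omega=\tilde\Omega$. So $\Omega_j$ converges.

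For small $\delta>0$, let $\lambda_j$ be the band point with $k_j(\lambda_j)=\pi n+\delta$. These points converge to the interior band point where $k=\pi n+\delta$. In a fixed disc about that point, the $\Omega_j$ are holomorphic with uniformly bounded imaginary parts. Hence $\Omega_j(\lambda_j)$ converges. By (2.7), $|\omega_n(q_j)-2\Omega_j(\lambda_j)|\le C\langle n\rangle\delta$. Since $\delta$ is arbitrary, $\omega_n(q_j)$ converges.

The functions $k$ coming from $\mathcal S_L$ form a normal family. It follows that (c) holds and that $\omega_0$ is bounded. By (2.7), $|\omega_{n+1}-\omega_n|\le C\langle n\rangle$, which gives (b).

*Step 4: general potentials.* Let $q\in\mathcal S_L$, and let finite-gap potentials $q_j$ converge to $q$ in $L^2$. Then $k_j\to k$ locally uniformly in $y\ge0$, and $|k_j-z|$ is uniformly bounded. So $q_j\in\mathcal S_{L+1}$ for large $j$. Define $\omega_n(q)=\lim\omega_n(q_j)$. Properties (a)–(c) pass to the limit. $\square$

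We now consider finitely many actions. Let $\varphi^N_t$ be the map obtained from $S_t=R_{t\omega}$ by rotating only the angles with $|n|\le N$. Put
$$d(q,q')=\|q-q'\|_{H^{-1}}+\|F_q-F_{q'}\|_\infty,\qquad \mathcal B_{L,b}=\{q\in\mathcal S_L:\|F_q\|_\infty\le b\}.$$

**Proposition 2.3.** *Fix $L$, $b$, $N$ and $t_0$.*

*(a) If $q\in\mathcal B_{L,b}$, $|n|\le N$, and $\vartheta$ is supported in $[-N,N]$, then $\|R_\vartheta q-q\|_\infty$ and $\|X_n(R_\vartheta q)\|_\infty$ are bounded by a constant.*

*(b) The maps $\varphi^N_t$, $|t|\le t_0$, are uniformly equicontinuous on $(\mathcal B_{L,b},d)$.*

*Proof.* If $Q_\zeta$ is the matrix $Q$ built from $\zeta$, the transfer matrix of $q+\zeta$ is $T(x,0;z)=F_q(x)U(x)$, where
$$U'=F_q^{-1}(izJ+Q_\zeta)F_q\,U,\qquad U(0)=I.$$
Hence $T$ and $M_x$ are bounded Lipschitz functions of $(F_q,\zeta)$ on bounded subsets of $C[0,1]\times L^1$, locally uniformly in $z$.

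(a) By (2.3) and (2.5), $\|X_n\|_{L^1}\le C$ on $\mathcal S_L$. So $\zeta=R_\vartheta q-q$ is bounded in $L^1$. The frame and the matrices $M_x$ of $q+\zeta$ are therefore bounded. By (2.1) and (2.3), so is $\|X_n(q+\zeta)\|_\infty$. Integration along the flows bounds $\|\zeta\|_\infty$.

(b) Let $d(q_j,q_j')\to0$, and fix $z$ with $y>0$. The eigenvalues $e^{\pm ik}$ are separated, so the two Floquet solutions, normalized by $\psi_1(0)=1$, differ by $o(1)$ uniformly on $[0,1]$. Their first components are bounded below because $|s_+|<1$. Thus $k_j-k_j'\to0$, and $\omega_n(q_j)-\omega_n(q_j')\to0$ by Proposition 2.2.

For large $j$, the contour $\Gamma_n$ of $q_j$ also serves for $q_j'$, and $1/\sin k_j-1/\sin k_j'\to0$ uniformly on it. These quantities are constant along the flows. Put $\zeta_j=R^n_\tau q_j-q_j$ and $\zeta_j'=R^n_\tau q_j'-q_j'$. By (2.3),
$$\|\partial_\tau(\zeta_j-\zeta_j')\|_\infty\le C\|\zeta_j-\zeta_j'\|_\infty+o(1).$$
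Gronwall's inequality gives $d(R^n_\tau q_j,R^n_\tau q_j')\to0$, uniformly in $\tau$. By (a), the flows are also uniformly Lipschitz in $\tau$ for the metric $d$. Composing $2N+1$ of them proves the claim. $\square$

## 3. Estimates for rough potentials

From now on $0<\alpha\le\frac1{12}$. For a small $\theta>0$, put
$$\gamma=\tfrac12-\alpha-\theta,\qquad a=\frac{\alpha+\theta}\gamma,\qquad c=\tfrac12-\alpha-5\theta.$$
At $\theta=0$ we have $2a\le\frac25<\frac5{12}\le c$. We may therefore fix $\theta$ so that
$$\gamma>\tfrac13,\qquad 2a+\theta<c<\tfrac12. \tag{3.1}$$

**Definition 3.1.** A *letter of frequency at most $\Lambda$* is a function $qe^{i\lambda x}$ or $\bar qe^{i\lambda x}$ with $|\lambda|\le\Lambda$. We denote by $K=K(q)$ the least number $K\ge1$ such that
$$\Big|\int_x^{x'}f_1\Big|\le K\Lambda^{\alpha+\theta}|x'-x|^\gamma,\qquad \Big|\iint_{x<x_1<x_2<x'}f_1(x_1)f_2(x_2)\Big|\le K^2\Lambda^{2\alpha+2\theta}|x'-x|^{2\gamma}$$
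for all $\Lambda\ge1$, all such letters $f_1,f_2$, and $0<x'-x\le1$.

Note that $K(q)\le1+\|q\|_{L^2}$ and $K(q+\zeta)\le C(K(q)+\|\zeta\|_\infty)$.

On an interval of length $h\le1$, give each letter the weight $K\Lambda^{\alpha+\theta}h^\gamma$, and give a constant function $y$ the weight $|y|h$. Since $\gamma>\frac13$, Lyons' extension theorem [Ly, Theorem 2.2.1] bounds all higher iterated integrals. If $f_1,\dots,f_j$ have weights $\delta_1,\dots,\delta_j$, and $[x,x']$ lies in the interval, then
$$\Big|\int_{x<x_1<\dots<x_j<x'}f_1(x_1)\cdots f_j(x_j)\Big|\le\frac{C^j\delta_1\cdots\delta_j}{\Gamma(1+j\gamma)}\Big(\frac{x'-x}h\Big)^{j\gamma}. \tag{3.2}$$

After conjugation by $e^{i\lambda xJ}$, the Dyson series of $T$ and of $G$ consist of such integrals. Suppose $2|\lambda|\le\Lambda$ and $|y|\le\Lambda^a$. Divide $[0,1]$ into equal *cells*, whose length $h$ is a small multiple of $K^{-1/\gamma}\Lambda^{-a}$. All weights are then small, and within a cell
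$$\|T(x',x;z)-e^{i\lambda(x'-x)J}\|\le\tfrac14. \tag{3.3}$$
In particular, $\|F_q\|_\infty\le\exp(CK^{1/\gamma})$.

We next introduce the modified energy. By (2.2), the quadratic part of $\operatorname{Im}k(i\kappa)-\kappa$ at $q=0$ is
$$\mathcal Q_\kappa(q)=\frac12\sum_n\frac{\kappa|\hat q(n)|^2}{\kappa^2+\pi^2n^2}.$$
For a suitable $c_\alpha>0$, the weight $\varpi(\kappa)=c_\alpha(\kappa^2-\pi^2)^{-\alpha}$ satisfies $\int_\pi^\infty\varpi\mathcal Q_\kappa\,d\kappa=\sum\langle n\rangle^{-2\alpha}|\hat q(n)|^2$. Define
$$\mathcal D_0(q)=\sum_n\langle n\rangle^{-2\alpha}|\hat q(n)|^2-\int_\pi^\infty\varpi(\kappa)\big(\operatorname{Im}k(i\kappa)-\kappa\big)\,d\kappa. \tag{3.4}$$
The integral in (3.4) is conserved by every $R_\vartheta$.

**Proposition 3.2.** *(a) Every $q\in L^2$ lies in $\mathcal S_L$ with $L=CK^{1/\gamma}$.*

*(b) Let $q\in\mathcal S_L$. With constants depending on $L$,*
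$$\sum_n\langle n\rangle^{2\theta}|\langle X_n,W\rangle|^2\le CK^{2/\gamma}\|W\|_{H^c}^2\quad\text{for all }W\in H^c, \tag{3.5}$$
$$\sum_n\langle n\rangle^{2\theta}\|X_n\|_{H^{-1}}^2+\sum_{|n|>N_0}\langle n\rangle^{2\theta}\|V_n\|_\infty^2\le CK^{2/\gamma}, \tag{3.6}$$
*where $N_0$ depends only on $L$.*

*(c) $\mathcal D_0$ is of class $C^1$ on $L^2$, and $\|\nabla\mathcal D_0\|_{H^c}\le CK^C$.*

*Proof.* (a) Let $0<y\le1$ and $\Lambda=2\langle\lambda\rangle$. By (3.3) and $|s_+|<1$, the function $\log\psi_1-i\lambda x$ changes by $O(1)$ on each cell. Hence $|k-z|\le CK^{1/\gamma}\langle\lambda\rangle^a$ near $\mathbb R$. Now apply the maximum principle to the bounded function $(k-z)(z+i)^{-a}$.

(b) Let $z\in\Gamma_n$ and $m\in\mathbb Z$, and use cells with $\Lambda=C(\langle n\rangle+\langle m\rangle)$. On a cell with left endpoint $x_j$ we have $G(x)=T(x,x_j)G(x_j)T(x,x_j)^{-1}$. So $\|G(x)\|$ is comparable to $\|G(x_j)\|$. By (3.2), the integral of $qe^{-2\pi imx}G_{11}$ over the cell is $O(\|G(x_j)\|)$. Summing over the cells,
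$$\|G\|_\infty+\Big|\int_0^1qe^{-2\pi imx}G_{11}\,dx\Big|\le CK^{1/\gamma}\Lambda^a\|G\|_{L^1}. \tag{3.7}$$

The equation $\partial_xG_{12}=2izG_{12}-2qG_{11}$ shows that $|\pi m-z|\,|\hat G_{12}(m)|$ obeys the same bound. We use this when $|m-n|\ge C\langle n\rangle^a$, and we use $|\hat G_{12}(m)|\le\|G\|_{L^1}$ otherwise. Integrating over $\Gamma_n$ with (2.5) gives
$$|\hat X_n(m)|\le CK^{1/\gamma}\frac{(\langle n\rangle+\langle m\rangle)^{2a}}{\langle m-n\rangle}.$$

Consider the matrix
$$\langle n\rangle^\theta(\langle n\rangle+\langle m\rangle)^{2a}\langle m-n\rangle^{-1}\langle m\rangle^{-c}.$$
Its dyadic block $\langle n\rangle\sim N_1$, $\langle m\rangle\sim N_2$ has norm at most $CN^{2a+\theta-c}\log(2N)$, where $N=\max(N_1,N_2)$. This follows from Schur's test if $N_1\sim N_2$, and from the Hilbert–Schmidt norm otherwise. By (3.1) these bounds are summable, which proves (3.5).

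Apply (3.5) to $W=\langle m\rangle^{-1}e^{2\pi imx}$ and sum over $m$. Since $c<\frac12$, this bounds the first term of (3.6). For $|n|>N_0$ we have $|z|\ge|n|$ on $\Gamma_n$. Then (3.7) with $m=0$, together with (2.5), gives $\|V_n\|_\infty\le CK^{1/\gamma}\langle n\rangle^{2a-1}$. This bounds the second term.

(c) Take $z=i\kappa$ with $\kappa\ge\pi$. Let $e$ be $G_{12}$ minus its linear part in $q$. By (2.2), the gradient of $\mathcal Q_\kappa-\operatorname{Im}k(i\kappa)$ is a fixed linear combination of $e$ and the conjugate of its analog for $G_{21}$. The two are estimated in the same way. We have
$$e'=-2\kappa e-2q(G_{11}-1). \tag{3.8}$$
We claim that for $0<x'-x\le1/\kappa$,
$$\Big|\int_x^{x'}q(G_{11}-1)\Big|\le CK^C\kappa^{-2\gamma}|x'-x|^\gamma. \tag{3.9}$$

Suppose first that $\delta=K\kappa^{-\gamma}$ is small. Use (3.2) with $h=1/\kappa$ and $\Lambda=1$, so that $q$ has weight $\delta$ and $\kappa$ has weight $1$. Then $T(x+h,x)=e^{-J}+O(\delta)$. It follows that $\sup|s_\pm|\le\frac12\sup|s_\pm|+C\delta$. Hence $G_{12}$ and $G_{21}$ are $O(\delta)$, and $G_{11}-1=O(\delta^2)$.

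Now expand $G$ in its Dyson series starting from $x$. In the change of $G_{11}$, the off-diagonal part of $G(x)$ is multiplied by at least one factor $q$ or $\bar q$, and the diagonal part by at least two. By (3.2), the left side of (3.9) is at most $C\delta^3(\kappa|x'-x|)^\gamma$, as required.

If $\delta$ is not small, then $\kappa\le CK^{1/\gamma}$. By (a) and Proposition 2.1(c), $\|G\|_{L^1}\le CK^{1/\gamma}$. The argument for (3.7), on cells of length comparable to $K^{-1/\gamma}$, bounds the left side of (3.9) by $CK^C|x'-x|^\gamma$. Since $\kappa^{2\gamma}\le CK^2$, the claim follows.

From (3.8) and (3.9) we get $\|e\|_\infty\le CK^C\kappa^{-3\gamma}$ and $\|e\|_{C^\gamma}\le CK^C\kappa^{-2\gamma}$. By interpolation,
$$\|e\|_{H^c}\le C\|e\|_{C^{c+\theta}}\le CK^C\kappa^{c+\theta-3\gamma}=CK^C\kappa^{2\alpha-1-\theta}.$$
This is integrable against $\varpi(\kappa)\,d\kappa$, uniformly on bounded subsets of $L^2$. $\square$

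## 4. Gaussian data below white noise

For $0<\varepsilon\le1$, we regularize (1.2) by
$$\xi^\varepsilon=\sum_n\big(\langle n\rangle^{-2\alpha}+4\pi^2\varepsilon^2n^2\big)^{-1/2}g_ne^{2\pi inx}. \tag{4.1}$$
This is almost surely a continuous function. Its law $\mu_\varepsilon$ is the Gaussian measure associated with the quadratic form
$$\mathcal E(q)=\sum\langle n\rangle^{-2\alpha}|\hat q(n)|^2+\varepsilon^2\int|q'|^2.$$

**Lemma 4.1.** *Let $q=\sum\beta_ng_ne^{2\pi inx}$, where $\beta\in\ell^2$ is even and $0\le\beta_n\le\langle n\rangle^\alpha$.*

*(a) All moments of $K(q)$ are bounded independently of $\beta$.*

*(b) If $\beta_n\to\langle n\rangle^\alpha$ for every $n$, then $q$ is Cauchy in probability for the metric $d$.*

*(c) All moments of $\varepsilon^2\big\||\xi^\varepsilon|^2\xi^\varepsilon\big\|_{H^c}$ are bounded independently of $\varepsilon$.*

*Proof.* (a) Let $h=x'-x$. Consider letters with frequencies $\lambda,\lambda'$ of modulus at most $\Lambda$, and allow imaginary parts of size at most $1$. Write $\mu=\pm2\pi n+\lambda$ and $\nu=\pm2\pi m+\lambda'$. Then $\beta_n^2\le C(\Lambda/h)^{2\alpha}\langle h\mu\rangle^{2\alpha}$.

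The integral $\mathcal I(\mu)=\int_0^he^{i\mu x}dx$ is $O(h\langle h\mu\rangle^{-1})$. So the single integrals in Definition 3.1 have variance at most $C\Lambda^{2\alpha}h^{1-2\alpha}$.

The kernel of the double integrals is $\mathcal T=(\mathcal I(\mu+\nu)-\mathcal I(\nu))/(i\mu)$, and
$$|\mathcal T|\le Ch^2\langle h\mu\rangle^{-1}\big(\langle h\nu\rangle^{-1}+\langle h(\mu+\nu)\rangle^{-1}\big).$$
Since $\alpha<\frac14$, their variance is at most $2\sum\beta_n^2\beta_m^2|\mathcal T|^2\le C\Lambda^{4\alpha}h^{2-4\alpha}$.

Up to a bounded factor, their mean is zero or $\sum\beta_n^2\mathcal T$, with $\mu=2\pi n+\lambda$ and $\nu=-2\pi n+\lambda'$. The terms with $|n|\le\Lambda+1/h$ contribute at most $C\Lambda^{2\alpha}h^{1-2\alpha}\log(2+\Lambda)$. For the other terms,
$$\mathcal T=\frac{\mathcal I(\lambda+\lambda')}{2\pi in}+O\Big(\frac{1+h\Lambda}{n^2}\Big).$$
The first part cancels between $n$ and $-n$, and the rest contributes at most $C\Lambda^{2\alpha}h^{1-2\alpha}$.

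These variables lie in the Wiener chaoses of order at most two, so all their moments obey the corresponding bounds. Kolmogorov's criterion for rough paths [FH, Theorem 3.1] gives bounds uniform in $x,x'$, with exponent $\gamma<\frac12-\alpha$. The integrals are holomorphic in $(\lambda,\lambda')$, so the mean value inequality controls the supremum over a unit square of frequencies. For high moments, the extra factor $\Lambda^\theta$ in Definition 3.1 allows us to sum over all squares.

(b) Clearly $q\to\xi$ in $L^2(\mathbb P;H^{-1})$. By dominated convergence in the sums above, the single and double integrals with $\lambda=\lambda'=0$ converge in $L^2(\mathbb P)$ on every interval. With (a) and interpolation, this gives convergence in probability as rough paths, with any exponent in $(\frac13,\gamma)$. By Lyons' continuity theorem [Ly, Theorem 2.2.2], the frames converge uniformly in probability.

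(c) Put $N=\varepsilon^{-1/(1+\alpha)}$. Then $\mathbb E|\xi^\varepsilon(x)|^2\le CN^{1+2\alpha}$ and
$$\mathbb E|\xi^\varepsilon(x)-\xi^\varepsilon(x')|^2\le CN^{1+2\alpha}\min(1,N|x-x'|).$$
Using the difference-quotient form of the $H^c$ norm, we find that every $L^p(\mathbb P)$ norm in question is at most $C\varepsilon^2N^{3/2+3\alpha+c}=CN^{-5\theta}$. $\square$

The measure $\mu_\varepsilon$ is not invariant, and we correct it by a weight. Put
$$\mathcal D=\mathcal D_0-\varepsilon^2\int|q|^4,\qquad \rho=e^{-\mathcal D},\qquad \nu_\varepsilon=\rho^{-1}\mu_\varepsilon.$$
The measure $\nu_\varepsilon$ is finite on balls of $L^2$. We shall not need any bound on its total mass.

**Proposition 4.2.** *The measure $\nu_\varepsilon$ is invariant under every $R_\vartheta$. The same holds if $\vartheta$ is a Borel function of $k$.*

*Proof.* Let $P_N$ be the Fourier truncation and $\mu^N$ the law of $P_N\xi^\varepsilon$. On the range of $P_N$, the field $P_NX_n$ is Hamiltonian, hence divergence free.

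By (3.4), $\mathcal E-\mathcal D$ is the sum of $\varepsilon^2\mathcal H$ and a function of $k$, so it is conserved by $R^n_\tau$. As $\mathcal E$ is diagonal in the Fourier basis, on the range of $P_N$ we have
$$d\mathcal E[P_NX_n]=d\mathcal E[X_n]=d\mathcal D[X_n].$$

Let $\phi$ be a $C^1$ function on $L^2$ with bounded support and bounded derivative. Integration by parts gives
$$\int d\phi[P_NX_n]\,e^{\mathcal D}d\mu^N=\int\phi\;d\mathcal D[(1-P_N)X_n]\,e^{\mathcal D}d\mu^N.$$
On the support of $\phi$, Proposition 2.1(a) gives $\|(1-P_N)X_n\|_\infty\le CN^{-1/2}$, and $e^{\mathcal D}(1+\|q\|_{L^3}^3)$ is bounded. Letting $N\to\infty$, we obtain $\int d\phi[X_n]\,d\nu_\varepsilon=0$.

The function $\phi\circ R^n_\tau$ is of the same type as $\phi$. So $\int\phi\circ R^n_\tau\,d\nu_\varepsilon$ does not depend on $\tau$. Invariance under the whole torus follows by continuity. Averaging over the torus then gives the last assertion. $\square$

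For $N\le N'\le\infty$, let $\varphi_t^{N,N'}$ be obtained from $R_{t\omega}$ by rotating only the angles with $N<|n|\le N'$. Thus $\varphi^{N,N}_t$ is the identity, and
$$S_t=\varphi^N_t\circ\varphi_t^{N,\infty},\qquad \varphi^{N'}_t=\varphi^N_t\circ\varphi_t^{N,N'}. \tag{4.2}$$
Fix $p>12/\theta$. With the Hilbert–Schmidt norm on matrices, put $\Theta(F)=(1,F)/(1+\|F\|^2)^{1/2}$ and
$$Z_x(q)=\big(1,\ q,\ \Theta(F_q(x))\big),\qquad Y_x=\rho^{1/p}Z_x.$$
These take values in the Hilbert space $\mathbb R\oplus H^{-1}\oplus\mathbb C^5$. The factor $\rho^{1/p}$ turns $L^p(\nu_\varepsilon)$ norms into Gaussian expectations. The first component of $Y_x$ records the weight itself.

**Proposition 4.3.** *Fix $L$ and $t_0$. For $N_0\le N\le N'<\infty$,*
$$\Big\|\sup_{t,x}\big\|Y_x\circ\varphi_t^{N,\infty}-Y_x\circ\varphi_t^{N,N'}\big\|\Big\|_{L^p(\mathcal S_L,\nu_\varepsilon)}\le C(N')^{-\theta/2}, \tag{4.3}$$
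*with $C$ independent of $\varepsilon$, $N$ and $N'$. The supremum is over dyadic rational values of $t/t_0\in[-1,1]$ and $x\in[0,1]$.*

*Proof.* Write $\|\cdot\|_p$ for the norm in (4.3), and $\partial_n$ for differentiation along $R^n_\tau$. Then
$$\partial_nY_x=\rho^{1/p}\big(\partial_nZ_x-p^{-1}Z_x\,d\mathcal D[X_n]\big).$$
We have $\partial_nq=X_n$, and the dressing equation (2.4) gives $\|\partial_n\Theta(F_q(x))\|\le C\|V_n\|_\infty$. By Proposition 3.2(c) and Lemma 4.1, all moments of $\|\nabla\mathcal D\|_{H^c}$ under $\mu_\varepsilon$ are uniformly bounded. Hence (3.5) and (3.6) yield
$$\Big\|\Big(\sum_{|n|>N}\|\partial_nY_x\|^2\Big)^{1/2}\Big\|_p\le CN^{-\theta},\qquad N\ge N_0. \tag{4.4}$$

On a finite-dimensional torus, Hilbert-valued functions satisfy the Poincaré inequality
$$\|Y-\mathbb EY\|_{L^p}\le C_p\Big\|\Big(\sum\|\partial_nY\|^2\Big)^{1/2}\Big\|_{L^p},$$
with $C_p$ independent of the dimension. This follows from Pisier's Gaussian inequality [P, Theorem 2.2], since a uniform angle is a Lipschitz function of a Gaussian variable.

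Apply this to the angles with $N<|n|\le N''$, integrate using Proposition 4.2, and let $N''\to\infty$. The torus acts strongly continuously on $L^p(\nu_\varepsilon)$. So $Y_x$ is within $CN^{-\theta}$ of its average over all angles with $|n|>N$. That average is unchanged when these angles are rotated. Therefore
$$\|Y_x\circ R_\vartheta-Y_x\|_p\le CN^{-\theta} \tag{4.5}$$
for every $\vartheta=\vartheta(k)$ supported in $|n|>N$.

Let $D(t,x)$ be the difference in (4.3). By (4.5) and invariance, $\|D(t,x)\|_p\le C(N')^{-\theta}$.

To estimate a time increment $\tau$, split the angles at $|n|=|\tau|^{-1/3}$. By (4.5), the higher ones contribute $C|\tau|^{\theta/3}$. By Proposition 2.2(b), (4.4) and the Cauchy–Schwarz inequality, the lower ones contribute $C|\tau|\cdot|\tau|^{-5/6}$. For increments in $x$, (3.2) gives $\|Z_x-Z_{x'}\|\le CK|x-x'|^\gamma$. Altogether,
$$\|D(t,x)-D(t',x')\|_p\le C(|t-t'|+|x-x'|)^{\theta/3}.$$
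The geometric mean of the two bounds is $C(N')^{-\theta/2}(|t-t'|+|x-x'|)^{\theta/6}$. Since $p\theta/6>2$, Kolmogorov's chaining argument gives (4.3). $\square$

We can now prove the main result.

**Theorem 4.4.** *Let $0<\alpha\le\frac1{12}$, and let $\xi$ and $\xi^\varepsilon$ be given by (1.2) and (4.1).*

*(a) As $\varepsilon\to0$, the solutions $S_t\xi^\varepsilon$ of (1.1) converge in probability in $C([-t_0,t_0];H^{-1}(\mathbb T))$, for every $t_0>0$. The limit $u(t)=\Phi_t(\xi)$ is a measurable function of $\xi$, and $u(0)=\xi$.*

*(b) For every $t$, the law of $u(t)$ is equivalent to the law of $\xi$.*

*(c) For all $t$ and $t'$, we have $\Phi_t(\Phi_{t'}(\xi))=\Phi_{t+t'}(\xi)$ almost surely.*

*Proof.* (a) Fix $\delta>0$. By Lemma 4.1, Proposition 3.2(a) and (3.3), there are $L$ and $b$ such that, for each $\varepsilon$, with probability at least $1-\delta$ we have $\xi^\varepsilon\in\mathcal B_{L,b}$ and $\|\xi^\varepsilon\|_{H^{-1}}\le b$.

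Dividing the integrand in (4.3) by $\rho^{1/p}$ turns it into an estimate under $\mu_\varepsilon$. Use it first with $N'=N$, and fix $N$ large. Outside an event of probability $2\delta$, and for all $t$ in the supremum, we then have
$$\rho(\varphi_t^{N,\infty}\xi^\varepsilon)\ge\tfrac12\rho(\xi^\varepsilon),\qquad \varphi_t^{N,\infty}\xi^\varepsilon\in\mathcal B_{L,2b},\qquad \|\varphi_t^{N,\infty}\xi^\varepsilon\|_{H^{-1}}\le2b. \tag{4.6}$$

Now let $N'\to\infty$ in (4.3). By (4.6), the first component shows that the ratio of the weights at $\varphi_t^{N,\infty}\xi^\varepsilon$ and $\varphi_t^{N,N'}\xi^\varepsilon$ tends to $1$. The other components then show that
$$\sup_td\big(\varphi_t^{N,\infty}\xi^\varepsilon,\varphi_t^{N,N'}\xi^\varepsilon\big)\to0$$
in probability on the event (4.6), uniformly in $\varepsilon$.

Apply $\varphi^N_t$ to both terms, and use (4.2) and Proposition 2.3(b). The paths are continuous in $t$, and $\delta$ is arbitrary. Hence, for every $\eta>0$,
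$$\lim_{N'\to\infty}\ \sup_\varepsilon\ \mathbb P\Big(\sup_{|t|\le t_0}d\big(S_t\xi^\varepsilon,\varphi^{N'}_t\xi^\varepsilon\big)>\eta\Big)=0. \tag{4.7}$$
For fixed $N'$, the paths $\varphi_t^{N'}\xi^\varepsilon$ are Cauchy in probability as $\varepsilon\to0$, uniformly in $|t|\le t_0$. This follows from Lemma 4.1(b) and Proposition 2.3(b). Together with (4.7), it proves (a).

(b), (c) We first show that for each $t$ and $\delta$ there is a constant $C$, independent of $\varepsilon$, such that
$$\mu_\varepsilon(S_t^{-1}B)\le4\delta+C\mu_\varepsilon(B)\qquad\text{for all Borel sets }B. \tag{4.8}$$
Suppose a map $\varphi$ preserves $\nu_\varepsilon$ and satisfies $\rho\circ\varphi\ge\rho/C$ outside a set of $\mu_\varepsilon$-measure $\delta$. Then $\mu_\varepsilon(\varphi^{-1}B)\le\delta+C\mu_\varepsilon(B)$. By (4.6) with $t_0=|t|$, this applies to $\varphi_t^{N,\infty}$, with $2\delta$ in place of $\delta$ and $C=2$.

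It also applies to $\varphi_t^N$. Outside a set of measure $\delta$, the quantities $K(q)$ and $\varepsilon^2\|q\|_{L^3}^3$ are bounded. By Proposition 2.3(a), they remain bounded along the flows with $|n|\le N$, and so does $\|X_n\|_\infty$. By Proposition 3.2(c), $d\mathcal D[X_n]$ is bounded along these flows. So $\mathcal D$ changes by a bounded amount. Composing the two maps gives (4.8).

Testing (4.8) against continuous functions and letting $\varepsilon\to0$, we obtain
$$\mathbb P(u(t)\in B)\le4\delta+C\,\mathbb P(\xi\in B). \tag{4.9}$$
Thus the law of $u(t)$ is absolutely continuous with respect to that of $\xi$, and the composition in (c) is well defined.

Given $\eta>0$, choose a continuous map $\phi:H^{-1}\to H^{-1}$ with $\mathbb P(\|\phi(\xi)-\Phi_t(\xi)\|>\eta)<\eta$. For small $\varepsilon$, part (a) gives $\mu_\varepsilon(\|\phi-S_t\|>2\eta)<2\eta$. Apply (4.8) at time $t'$ to this set, and let $\varepsilon\to0$. We get
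$$\mathbb P\big(\|\phi(u(t'))-u(t+t')\|>2\eta\big)\le4\delta+2C\eta.$$
By (4.9), we also have $\mathbb P(\|\phi(u(t'))-\Phi_t(u(t'))\|>\eta)\le4\delta+C\eta$. Letting $\eta\to0$ and then $\delta\to0$ proves (c). Finally, $\Phi_{-t}$ inverts $\Phi_t$ almost surely, so the two laws in (b) are equivalent. $\square$

**Corollary 4.5.** *For each $t$, $S_t\xi^\varepsilon\to u(t)$ in probability in $H^s$ for every $s<-\frac12-\alpha$, while $u(t)\notin H^{-1/2-\alpha}$ almost surely. The nonlinear term of (1.1), evaluated on $S_t\xi^\varepsilon$, converges in probability as a space-time distribution to $i\partial_tu+\partial_x^2u$.*

*Proof.* By (4.8), the $H^s$ norms of $S_t\xi^\varepsilon$ are bounded in probability for every $s<-\frac12-\alpha$. Interpolation with Theorem 4.4(a) gives the first assertion. The second follows from Theorem 4.4(b), and the third from the equation. $\square$

**Remark 4.6.** (a) By (4.7), $u(t)=\lim_{N\to\infty}\lim_{\varepsilon\to0}\varphi_t^N\xi^\varepsilon$. By Lemma 4.1(b) and Proposition 2.3, the inner limit is the same for every even regularization, including sharp Fourier truncation. In this sense the flow is intrinsic. However, we have proved convergence of the full solutions $S_t\xi^\varepsilon$ only for the regularization (4.1).

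(b) The bound $\alpha\le\frac1{12}$ comes from the condition $2a+\theta<c$, and we do not claim that it is sharp. Heuristically $v(\lambda)$ has size $|\lambda|^{2\alpha}$, so the integral of $v^3$ in (2.8) should diverge at $\alpha=\frac16$. This suggests that a second renormalization of the phase is needed there. The focusing equation is not covered, since the argument uses the self-adjointness of the Dirac operator.

## References

[B1] J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, *Geom. Funct. Anal.* 3 (1993), 107–156.

[B2] J. Bourgain, Periodic nonlinear Schrödinger equation and invariant measures, *Comm. Math. Phys.* 166 (1994), 1–26.

[CO] J. Colliander and T. Oh, Almost sure well-posedness of the cubic nonlinear Schrödinger equation below $L^2(\mathbb T)$, *Duke Math. J.* 161 (2012), 367–414.

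[DNY1] Y. Deng, A. Nahmod and H. Yue, Random tensors, propagation of randomness, and nonlinear dispersive equations, *Invent. Math.* 228 (2022), 539–686.

[DNY2] Y. Deng, A. Nahmod and H. Yue, The probabilistic scaling paradigm, *Vietnam J. Math.* 52 (2024).

[FH] P. Friz and M. Hairer, *A Course on Rough Paths*, Springer, 2014.

[GH] A. Grünrock and S. Herr, Low regularity local well-posedness of the derivative nonlinear Schrödinger equation with periodic initial data, *SIAM J. Math. Anal.* 39 (2008), 1890–1920.

[GK] B. Grébert and T. Kappeler, *The Defocusing NLS Equation and Its Normal Form*, European Mathematical Society, 2014.

[KM] T. Kappeler and J.-C. Molnar, On the well-posedness of the defocusing mKdV equation below $L^2$, *SIAM J. Math. Anal.* 49 (2017).

[KMV] R. Killip, J. Murphy and M. Vişan, Invariance of white noise for KdV on the line, *Invent. Math.* 222 (2020), 203–282.

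[KT] T. Kappeler and P. Topalov, Global wellposedness of KdV in $H^{-1}(\mathbb T,\mathbb R)$, *Duke Math. J.* 135 (2006), 327–360.

[KVZ] R. Killip, M. Vişan and X. Zhang, Low regularity conservation laws for integrable PDE, *Geom. Funct. Anal.* 28 (2018), 1062–1090.

[Li] L.-C. Li, Some remarks on CMV matrices and dressing orbits, *Int. Math. Res. Not.* (2005).

[Ly] T. Lyons, Differential equations driven by rough signals, *Rev. Mat. Iberoamericana* 14 (1998), 215–310.

[MV] H. McKean and K. Vaninsky, Action-angle variables for the cubic Schrödinger equation, *Comm. Pure Appl. Math.* 50 (1997), 489–562.

[OQV] T. Oh, J. Quastel and B. Valkó, Interpolation of Gibbs measures with white noise for Hamiltonian PDE, *J. Math. Pures Appl.* 97 (2012), 391–410.

[OT] T. Oh and N. Tzvetkov, On probabilistic ill-posedness, arXiv:2607.07628.

[OTW] T. Oh, N. Tzvetkov and Y. Wang, Solving the 4NLS with white noise initial data, *Forum Math. Sigma* 8 (2020).

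[OW] T. Oh and Y. Wang, Global well-posedness of the one-dimensional cubic nonlinear Schrödinger equation in almost critical spaces, *J. Differential Equations* 269 (2020), 612–640.

[P] G. Pisier, Probabilistic methods in the geometry of Banach spaces, in *Probability and Analysis*, Lecture Notes in Math. 1206, Springer, 1986, 167–241.

[STS] M. Semenov-Tian-Shansky, Dressing transformations and Poisson group actions, *Publ. RIMS* 21 (1985), 1237–1260.

[Tz] N. Tzvetkov, Quasiinvariant Gaussian measures for one-dimensional Hamiltonian partial differential equations, *Forum Math. Sigma* 3 (2015).

[WN] *Cubic NLS on the circle with white-noise initial data: a strong solution*, preprint, arXiv:2612.12903.
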